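\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{mlem}{Main Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\po}{\partial\Omega}
\newcommand{\pr}{\partial^*\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Wedge points and the regularity of\\ Poisson kernel free boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Alt and Caffarelli proved (see \cite{AC}) that, under natural growth conditions, a domain with H\"older continuous Poisson kernel has $C^{1,\alpha}$ boundary wherever the boundary is flat enough. Preiss and Toro \cite{PT}, building on the symmetry theorem of Lewis and Vogel \cite{LV}, showed that flatness need not be assumed when the kernel is almost constant on the whole boundary. In this paper we assume neither flatness nor small oscillation. We show that if the kernel is Lipschitz then, apart from points where the boundary has density two, the singular set has codimension at least two in the boundary.

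Let $\Omega\subset\RR^{n+1}$, $n\ge2$, be a bounded domain with $0\in\Omega$ and $\HH^n(\po)<\infty$. We write $G$ and $\omega$ for the Green function and the harmonic measure with pole $0$, and we suppose that $\omega=h\,\HH^n\res\po$. The reduced boundary is $\pr$, and $\omega_n$ is the volume of the unit ball of $\RR^n$. We recall the theorem of Preiss and Toro before stating ours.

\begin{theorem}[\cite{PT}]\label{thmPT}
Suppose that $\HH^n(\po\cap B(P,r))\le Cr^n$ for $P\in\po$ and $0<r<1$. For each small $\delta>0$ there is $\ep>0$ such that $\po$ is $\delta$-Reifenberg flat if $\sup|\log h|<\ep$.
\end{theorem}

\begin{theorem}\label{thmA}
Suppose that $\po$ is Ahlfors regular, that $\HH^n(\po\setminus\pr)=0$, and that $h$ is positive and Lipschitz. Then $\po$ is the disjoint union of three sets $\mathcal R$, $\mathcal C$, $\mathcal S$ with the following properties.
\begin{enumerate}
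\item[(i)] $\mathcal R$ is relatively open, and near each of its points $\Omega$ is the region on one side of a $C^{1,\alpha}$ graph.
\item[(ii)] $\HH^n(\mathcal C)=0$. At $P\in\mathcal C$ every blow-up of $G$ has the form $h(P)|\langle X,\nu\rangle|$ with $|\nu|=1$, and
\begin{equation}\label{two}
\lim_{r\to0}\frac{\HH^n(\po\cap B(P,r))}{\omega_nr^n}=2 .
\end{equation}
\item[(iii)] $\mathcal S$ has Hausdorff dimension at most $n-2$.
\end{enumerate}
In particular, if the upper density of $\po$ is less than $2$ at every point, then $\po$ is $C^{1,\alpha}$ outside a closed set of dimension at most $n-2$.
\end{theorem}

The statement is local and holds for all weak solutions in the sense of \cite{AC}. In that class the bound $n-2$ is attained, and points of $\mathcal C$ do occur.

The obstacle is the family of \emph{wedges} $\theta|\langle X,\nu\rangle|$. They are the blow-ups of $G$ at points where $\Omega^c$ has density zero. Every wedge with $0<\theta<1$ is a limit of smooth solutions with $h=1$, whose zero sets are periodic rows of small holes (see \cite{BSS}, \cite{Tr}). So closeness to a wedge gives no regularity, and one has to exclude infinitely many shrinking holes accumulating at a point. We do this for all stationary solutions of the one-phase problem (Definition \ref{defstat}), with no assumption of minimality, stability or finite topology.

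\begin{theorem}\label{thmB}
Let $u$ be a stationary solution with Lipschitz coefficient $h$. Suppose that one blow-up of $u$ at $P$ is $\theta|\langle X,\nu\rangle|$, where $|\nu|=1$, $\theta>0$ and $\theta\ne h(P)$. Then $u=|v|$ near $P$, where $v$ is harmonic and $\nabla v(P)\ne0$. In particular the free boundary is a real analytic hypersurface near $P$.
\end{theorem}

The exclusion of $\theta=h(P)$ is necessary. We do not bound the dimension of the corresponding set $\mathcal C$, and we leave open whether it is at most $n-1$ when $h$ is constant.

The monotonicity formula that we use, and dimension reduction for this problem, are due to Weiss \cite{W}. They control the points where the zero phase has positive density. The closest earlier result on the remaining points is that of Kriventsov and Weiss \cite{KW}, who proved that the free boundary of a stationary solution is rectifiable and has locally finite measure. Other regularity theorems for the Poisson kernel rule out wedges by hypothesis, through Reifenberg flatness \cite{KT}, two-sided accessibility \cite{AMT}, or a Lipschitz boundary \cite{DR}. Planar solutions with restricted topology are described in \cite{JK} and \cite{Tr}. For minimal surfaces the analogue of a row of holes is Scherk's surface, recently characterized by Bi \cite{Bi}. Simon's analysis of cylindrical tangent cones \cite{S1} needs points of top density all along the axis, whereas Theorem \ref{thmB} needs only one.

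Section 2 contains the definitions and the $\ep$-regularity theorem behind both results. In section 3 we compare $u$ with $|v|$, for $v$ harmonic, and show that the error concentrates on a hyperplane. There it defines a positive definite, divergence free matrix measure, which cannot decay quickly at any point. Comparison with a Lipschitz approximation goes back to De Giorgi and Almgren, and defect measures of this kind are familiar from \cite{AS} and \cite{L}. In section 4 we turn this into a doubling inequality and play it against the monotonicity formula. Section 5 contains the proofs of Theorems \ref{thmA} and \ref{thmB}.

\section{Preliminaries}

We put $d=n+1$ and write $X=(x,y)\in\RR^n\times\RR$ and $e=(0,1)$. Primes denote components and derivatives in the $x$ directions. For $p\in\RR^d$ let
\[
S(p)=|p|^2I-2\,p\otimes p .
\]

\begin{defn}\label{defstat}
Let $\OO\subset\RR^d$ be open and let $h$ be positive and Lipschitz in $\OO$. A \emph{stationary solution} with coefficient $h$ is a pair $(u,Z)$ such that $u\ge0$ is locally Lipschitz in $\OO$ and harmonic in $\{u>0\}$, the set $Z\subset\{u=0\}$ is measurable, and
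\begin{equation}\label{inner}
\int S(\nabla u):D\xi=\int_Z\dv(h^2\xi)\qquad\text{for all }\xi\in C_c^\infty(\OO;\RR^d).
\end{equation}
\end{defn}

Thus $\int|\nabla u|^2+h^2(1-\one_Z)$ is stationary under domain variations. For $h=1$ these are the variational solutions of \cite{KW}. By approximation, \eqref{inner} holds for compactly supported Lipschitz fields. The class is preserved when $u$ and $h$ are multiplied by the same positive constant, and under the rescaling
\[
u_{P,r}(X)=u(P+rX)/r,\qquad Z_{P,r}=(Z-P)/r,\qquad h_{P,r}(X)=h(P+rX).
\]
The next two lemmas are essentially contained in \cite{W} and \cite{KW}. We include the short proofs.

\begin{lemma}\label{lemcomp}
Let $u\ge0$ be harmonic in $\{u>0\}$, with $|\nabla u|\le L$ in $\OO$.
\begin{enumerate}
\item[(a)] $u$ is subharmonic, $\Delta u(B(P,r))\le C_nLr^n$ if $B(P,2r)\subset\OO$, and $|\dv S(\nabla u)|\le2L\Delta u$ as measures. Moreover
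\begin{equation}\label{outer}
\int\nabla u\cdot\nabla(\varphi u)=0\qquad\text{for all }\varphi\in C_c^\infty(\OO).
\end{equation}
\item[(b)] A locally bounded sequence $u_k$ of such functions has a subsequence converging locally uniformly and in $H^1_{\rm loc}$ to such a function.
\item[(c)] If $(u,Z)$ is stationary then $h^2|\nabla\one_Z|\le2L\Delta u$. If the pairs $(u_k,Z_k)$ in (b) are stationary and $h_k$ tends to a positive constant in Lipschitz norm, then along a subsequence $\one_{Z_k}$ converges in $L^1_{\rm loc}$ to a characteristic function, and the limit pair is stationary.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $u$ has the local sub-mean value property, and a cutoff function gives the bound on $\Delta u$. Its mollifications satisfy $\dv S(\nabla u_t)=-2\Delta u_t\,\nabla u_t$ and $\Delta u_t\ge0$, which gives the bound on $\dv S(\nabla u)$. For \eqref{outer}, test with $\varphi(u-t)^+$ and let $t\to0$. This identity reads $2\int\varphi|\nabla u|^2=\int u^2\Delta\varphi$, so it upgrades uniform convergence to $H^1_{\rm loc}$ convergence in (b). Finally, \eqref{inner} says that $\dv S(\nabla u)=h^2\nabla\one_Z$, so (c) follows from (a) and compactness in $BV$.
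\end{proof}

If $u(P)=0$, a \emph{blow-up} at $P$ is a limit $(u_0,Z_0)$ of $(u_{P,r},Z_{P,r})$ along a sequence $r\to0$. It is stationary in $\RR^d$ with coefficient $h(P)$. Let
\[
W(P,r)=r^{-d}\int_{B(P,r)}\big(|\nabla u|^2-h^2\one_Z\big)-r^{-d-1}\int_{\partial B(P,r)}u^2\,d\HH^n,
\]
and let $W_0$ be the same quantity for $(u_0,Z_0)$.

\begin{lemma}\label{lemW}
Let $(u,Z)$ be stationary and $u(P)=0$.
\begin{enumerate}
\item[(a)] The density $\Theta(P)=\lim_{r\to0}|Z\cap B(P,r)|/|B(P,r)|$ exists, every blow-up $u_0$ is homogeneous of degree one, and
\begin{equation}\label{Wlow}
W(P,r)\ge W(P,0+)-C_nr\|\nabla h^2\|_{L^\infty(B(P,r))},\quad W(P,0+)=-h(P)^2\omega_d\Theta(P).
\end{equation}
\item[(b)] If $u_0(P')=0$ and $W_0(P',r)\ge W(P,0+)$ for all $r>0$, then $P'\cdot\nabla u_0=0$.
\item[(c)] If $\Theta(P)=0$, every blow-up has the form $u_0=\theta|\langle X,\nu\rangle|$ with $\theta\ge0$.
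\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{inner} and \eqref{outer} with approximations of $(X-P)\one_{B(P,r)}$ and $\one_{B(P,r)}$. For a.e.\ $r$ this gives
\[
\partial_rW(P,r)=\frac2{r^{d}}\int_{\partial B(P,r)}\Big(\partial_ru-\frac ur\Big)^2d\HH^n-\frac1{r^{d+1}}\int_{Z\cap B(P,r)}(X-P)\cdot\nabla h^2 .
\]
As $W$ is bounded, $W(P,0+)$ exists and the inequality in \eqref{Wlow} holds. For a blow-up, $W_0(0,r)=W(P,0+)$ for all $r$, so $u_0$ is homogeneous. Then \eqref{outer} gives $W_0(0,r)=-h(P)^2r^{-d}|Z_0\cap B(0,r)|$, and (a) follows.

The function $W_0(P',r)$ is nondecreasing and tends to $W(P,0+)$ as $r\to\infty$. In (b) it is therefore constant, so $u_0$ is homogeneous about both $0$ and $P'$. This gives $P'\cdot\nabla u_0=0$.

In (c) we have $|Z_0|=0$, so $W_0(P',0+)=0$ at every zero $P'$ of $u_0$. By (b), $\{u_0=0\}$ is the subspace along which $u_0$ is invariant. If $u_0\not\equiv0$ then $\Delta u_0\neq0$, and the growth bound for $\Delta u_0$ forces this subspace to be a hyperplane. By \eqref{inner} the slopes on its two sides agree.
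\end{proof}

We can now state the main theorem. It is proved in section 4.

\begin{theorem}\label{thmmain}
Let $L>0$, $\theta>0$ and $\theta\ne1$. There is $\delta=\delta(n,\theta,L)>0$ with the following property. Let $(u,Z)$ be stationary in $B(0,2)$, with
\[
|\nabla u|\le L,\qquad |h-1|+|\nabla h|\le\delta,\qquad\big|u-\theta|y|\big|\le\delta .
\]
If $u(0)=0$ and $\Theta(0)=0$, then in $B(0,1/2)$ the set $Z$ is null and $u=|v|$, where $v$ is harmonic and $\partial_yv\ge\theta/2$.
\end{theorem}

\section{Rough geometric properties}

In this section and the next, $\theta\neq1$ and $L$ are fixed and all solutions satisfy $|\nabla u|\le L$. Constants depend only on $n,\theta,L$ unless we indicate otherwise.

We begin by giving $u$ a sign. Fix a smooth odd function $s:\RR\to[-1,1]$ with $s(t)=1$ for $t\ge\theta/2$. Let $U=u\,s(\partial_yu)$ in $\{u>0\}$ and $U=0$ elsewhere, and put
\[
T=\{u=0\}\cup\{u>0,\ |\partial_yu|<\theta/2\}.
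\]
Then $Z\subset T$ and $|U|\le u$. Moreover
\begin{equation}\label{sign}
(U,\nabla U)=\pm(u,\nabla u)\quad\text{and}\quad\partial_yU=|\partial_yu|\ge\theta/2\qquad\text{outside }T .
\end{equation}
Suppose that $u(P)=0$ and $B(P,2r)\subset\OO$. If $X\in B(P,r)$ is at distance $\rho>0$ from $\{u=0\}$, then $u(X)\le L\rho$ and $|D^2u(X)|\le C/\rho$. Hence $U$ is Lipschitz in $B(P,r)$, with $|\nabla U|\le C$.

\begin{defn}
For such a ball $B=B(P,r)$, let $v_B$ be the harmonic function with $U-v_B\in H^1_0(B)$, and set
\[
E(P,r)=r^{-d}\int_B\big(\one_T+|\nabla U-\nabla v_B|^2\big),\qquad
f(P,r)=r^{-d}\int_B\big(\one_T+|\nabla U-\theta e|^2\big).
\]
We also write $E(B)$ and $f(B)$. The ball is \emph{$\delta$-flat} if $f(P,r)\le\delta$ and $|h-1|+r|\nabla h|\le\delta$ in $B(P,2r)$. Flat balls are always centered at zeros of $u$.
\end{defn}

Since $\nabla v_B$ is the orthogonal projection of $\nabla U$ onto the gradients of harmonic functions, we have $E\le f$ and
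\begin{equation}\label{mono}
E(P',r')\le(r/r')^dE(P,r)\qquad\text{if }B(P',r')\subset B(P,r).
\end{equation}
The function $f$ also satisfies \eqref{mono}.

The Main Lemma describes the shape of $E$ in very flat balls.

\begin{mlem}
Let $(u_k,Z_k)$ be stationary in $B(0,2)$. Suppose that $B=B(0,1)$ is $\delta_k$-flat for $u_k$, with $\delta_k\to0$, and that its excess $E_k=E(0,1)$ is positive. Let $v_k$ be the corresponding function $v_B$ and let $w_k=U_k-v_k$. Then $w_k/\sqrt{E_k}\rightharpoonup0$ in $H^1_0(B)$. Along a subsequence, the weak limits of measures in $B$
\begin{gather*}
\tau=\lim\frac{\one_{T_k}}{E_k},\qquad\lambda=\lim\frac{\one_{T_k}+|\nabla w_k|^2}{E_k},\\
\gamma=\lim\frac{|\nabla w_k|^2+\one_{T_k}(|\nabla u_k|^2-|\nabla U_k|^2)-\one_{Z_k}}{E_k}
\end{gather*}
exist, and there is a measure $\mu\ge0$ on $B\cap\{y=0\}$ such that
\begin{gather}
\gamma=-2\mu,\qquad C^{-1}\mu\le\tau\le\lambda\le C\mu,\label{ML1}\\
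r^{-d}\mu(B(0,r))\ \text{ is nonincreasing for }0<r<1.\label{ML2}
\end{gather}
\end{mlem}

Its proof needs two lemmas. The second is the only place where $\theta\ne1$ is used.

\begin{lemma}\label{lemflat}
For every $\ep>0$ there is $\delta>0$ such that the following hold if $B(0,1)$ is $\delta$-flat.
\begin{enumerate}
\item[(a)] $|U-\theta y|+\big|u-\theta|y|\big|\le\ep$ in $B(0,1)$.
\item[(b)] The set $B(0,1-\ep)\cap\{|y|>\ep\}$ does not meet $T$, and $U$ is harmonic there.
\item[(c)] Each point of $B(0,1-\ep)\cap\{y=0\}$ is within $\ep$ of a zero of $u$.
\end{enumerate}
Conversely, if $u_k(0)=0$ and $u_k\to\theta|y|$ uniformly in $B(0,2)$, then $f_k(0,1)\to0$.
\end{lemma}

\begin{proof}
Take a sequence with $\delta_k\to0$. The $U_k$ are uniformly Lipschitz and vanish at $0$, so $U_k\to\theta y$ uniformly. Since $u_k=|U_k|$ outside $T_k$ and $|T_k\cap B(0,1)|\to0$, also $u_k\to\theta|y|$ uniformly. Away from $\{y=0\}$ the $u_k$ are then harmonic and converge locally in $C^1$. This gives (b), and by bounded convergence it also gives the converse. If (c) failed, $\theta|y|$ would be harmonic near a point of $\{y=0\}$.
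\end{proof}

\begin{lemma}\label{lem1d}
There is $\delta_1>0$ such that for every $\ep>0$ there is $\sigma>0$ with the following property. If $(u,Z)$ is stationary in $B=B(0,1)$ and
\[
|h-1|+|\nabla h|\le\sigma,\qquad\int_B\big||\partial_yu|-\theta\big|^2\le\delta_1,\qquad\int_B|\nabla'u|^2\le\sigma,
\]
then $|T\cap B|\le\ep$.
\end{lemma}

\begin{proof}
Fix $\delta_1<\omega_d\min(\theta/2,|1-\theta|)^2$, and take a sequence of counterexamples with $\sigma\to0$. If $u_k(0)$ is bounded, a subsequence converges to a stationary pair $(u,Z)$ with $h=1$ and $u=u(y)$. Horizontal fields in \eqref{inner} give $\nabla'\one_Z=0$, and vertical fields give $\partial_y((\partial_yu)^2+\one_Z)=0$. So
\[
(\partial_yu)^2+\one_Z=\kappa^2\quad\text{a.e. in }B
\]
for a constant $\kappa\ge0$. If $u_k(0)\to\infty$ along a subsequence, then $u_k$ is harmonic and $u_k-u_k(0)$ subconverges to a linear function of $y$. The same equation then holds with $Z=\emptyset$.

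If $\kappa=1$ then $|\partial_yu|\in\{0,1\}$ a.e., which contradicts the choice of $\delta_1$. Thus $\kappa\ne1$. As $\partial_yu=0$ a.e.\ in $Z$, it follows that $|Z|=0$ and $|\partial_yu|=\kappa$. The choice of $\delta_1$ gives $\kappa>\theta/2$. Since $|\partial_yu_k|\to\kappa$ in measure, $|T_k\cap B|\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Lemma]
We omit the index $k$, except on $E_k$. By Lemma \ref{lemflat} and the maximum principle, $v\to\theta y$ uniformly, and hence smoothly on compact subsets of $B$. Define
\[
g=\nabla'w\ \text{ outside }T,\qquad g=\nabla'u\ \text{ in }T .
\]
Then $|g|^2\le C(\one_T+|\nabla w|^2)$. After passing to a subsequence, $\tau,\lambda,\gamma$ exist and $g\otimes g/E_k$ converges to a positive semidefinite $n\times n$ matrix measure $M$. We put $\mu=\operatorname{tr}M$, so that $\mu\le C\lambda$.

\emph{Step 1: an identity.} For $\xi\in C_c^\infty(B;\RR^d)$ and $\varphi\in C_c^\infty(B)$, let
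\[
\QQ(z)=S(\nabla z):D\xi+2\nabla z\cdot\nabla(\varphi z).
\]
By \eqref{inner} and \eqref{outer}, $\int\QQ(u)=\int_Z\dv(h^2\xi)$. By \eqref{sign}, $\QQ(u)=\QQ(U)$ outside $T$. We expand $\int\QQ(v+w)$. As $v$ is harmonic, $\int\QQ(v)=0$ and $\int\nabla v\cdot\nabla(\varphi w)=0$. The mixed term in $S(\nabla v+\nabla w)$ is
\[
2\big[(\nabla v\cdot\nabla w)I-\nabla v\otimes\nabla w-\nabla w\otimes\nabla v\big],
\]
and its distributional divergence is $-2\Delta w\,\nabla v$. Therefore
\begin{equation}\label{master}
2\int\nabla w\cdot\nabla(\xi\cdot\nabla v-\varphi v)=\int\QQ(w)+\int_T\big(\QQ(u)-\QQ(U)\big)-\int_Z\dv(h^2\xi).
\end{equation}

Take $\varphi=0$ and $\xi=\psi\nabla v/|\nabla v|^2$, with $\psi\in C_c^\infty(B)$ fixed. Then \eqref{master} gives $\int\nabla w\cdot\nabla\psi=O(E_k)$. Every weak limit of $w/\sqrt{E_k}$ is thus harmonic and belongs to $H^1_0(B)$, so it is zero. In particular $\int_Bw^2=o(E_k)$. On a compact subset of $B\setminus\{y=0\}$, for large $k$, the set $T$ is absent and $w$ is harmonic nearby. Hence all the limit measures are carried by $\{y=0\}$.

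\emph{Step 2: the limit equations.} Let $\varphi\in C_c^\infty(B)$, and let $\eta\in C_c^\infty(B;\RR^n\times\{0\})$ be independent of $y$ near $\{y=0\}$. In \eqref{master} take
\[
\xi=\eta+(\varphi v-\eta\cdot\nabla v)\frac{\nabla v}{|\nabla v|^2}.
\]
The left side vanishes identically, and $\xi\to\xi_\infty=\eta+\varphi ye$ in $C^1$. On $\{y=0\}$ we have $\dv\xi_\infty=\dv'\eta+\varphi$ and
\[
S(p):D\xi_\infty+2\varphi|p|^2=(\dv'\eta+\varphi)|p|^2+2\varphi|p'|^2-2\,p'\cdot D'\eta\,p' .
\]
The remaining terms $2z\nabla z\cdot\nabla\varphi$ contribute $o(E_k)$. For $z=w$ this follows from Step 1. For $z=u$ and $z=U$ it holds because $u\to0$ uniformly on $T\cap\operatorname{supp}\varphi$. Also $\nabla'v\to0$ locally uniformly, so
\[
\nabla'w\otimes\nabla'w+\one_T(\nabla'u\otimes\nabla'u-\nabla'U\otimes\nabla'U)=g\otimes g+o(1)\one_T .
\]
Divide \eqref{master} by $E_k$ and let $k\to\infty$. Since $h\to1$ and $\nabla h\to0$, we obtain
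\[
\int(\dv'\eta+\varphi)\,d\gamma+2\int\varphi\,d\mu-2\int D'\eta:dM=0 .
\]
With $\eta=0$ this gives $\gamma=-2\mu$. With $\varphi=0$ it then gives
\begin{equation}\label{divfree}
\int D'\eta:d(\mu I+M)=0 .
\end{equation}
Since $\gamma\le0$ and $\nabla u,\nabla U$ are bounded, the definition of $\gamma$ also shows that
\begin{equation}\label{lt}
\lambda\le C\tau .
\end{equation}

\emph{Step 3: monotonicity.} Let $\psi\ge0$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $r<1$, use \eqref{divfree} with $\eta=x\psi(t)$ near $\{y=0\}$, where $t=|x|/r$. Since $M\ge0$ and $\psi'\le0$,
\[
0=(n+1)\int\psi\,d\mu+\int t\psi'(t)\Big(d\mu+\frac{x\otimes x}{|x|^2}:dM\Big)\le(n+1)\int\psi\,d\mu+\int t\psi'(t)\,d\mu .
\]
Thus $J(r)=\int\psi(|x|/r)\,d\mu$ satisfies $rJ'(r)\le(n+1)J(r)$. Letting $\psi$ increase to $\one_{[0,1)}$ gives \eqref{ML2}.

\emph{Step 4: $\tau\le C\mu$.} Let $\delta_2=\min\{\delta_1/(3+\theta^2),\,\omega_d/2\}$. Fix $\ep>0$, the corresponding $\sigma$ of Lemma \ref{lem1d}, and a compact set $K\subset B$. For large $k$, every density point $X\in K$ of $T$ is the center of a ball $B_X$ of radius $\rho\le(E_k/\delta_2)^{1/d}$ with
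\begin{equation}\label{stop}
\int_{B_X}\big(\one_T+|\nabla w|^2\big)=\delta_2\rho^d .
\end{equation}
This follows by continuity in $\rho$. These radii tend to zero uniformly. By \eqref{sign}, on these balls
\[
\big||\partial_yu|-\theta\big|\le|\nabla w|+o(1)\ \text{ outside }T,\qquad|\nabla'u|\le|g|+o(1),
\]
and $\big||\partial_yu|-\theta\big|\le\theta$ a.e.\ in $T$. So for large $k$ the first two hypotheses of Lemma \ref{lem1d} hold in $B_X$ after rescaling. Hence either $|T\cap B_X|\le\ep\rho^d$ or $\int_{B_X}|g|^2\ge\sigma\rho^d/4$. In both cases \eqref{stop} yields
\[
|T\cap B_X|\le\frac{\ep}{\delta_2}\int_{B_X}\big(\one_T+|\nabla w|^2\big)+\frac{4\delta_2}{\sigma}\int_{B_X}|g|^2 .
\]
By Besicovitch's theorem, a subfamily with bounded overlap covers almost all of $T\cap K$. Multiply by the supremum over $B_X$ of a nonnegative continuous function supported in $K$, sum, and let $k\to\infty$. We get
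\[
\tau\le C_n\frac{\ep}{\delta_2}\lambda+C_n\frac{\delta_2}{\sigma}\mu .
\]
By \eqref{lt}, the first term is absorbed for a small fixed $\ep$. Together with $\mu\le C\lambda$ and \eqref{lt}, this proves \eqref{ML1}.
\end{proof}

\section{Fine geometric properties}

The proof of Theorem \ref{thmmain} rests on the four lemmas below. The first keeps track of flatness, the next two bound the excess from below, and the last bounds it from above.

\begin{lemma}\label{lemdrift}
Let $B_0,\dots,B_{j+1}$ be balls centered at zeros of $u$, with $2B_0\subset\OO$. Suppose that $B_{i+1}\subset\frac34B_i$ and that the radius of $B_{i+1}$ is $a$ times that of $B_i$. Then
\[
f(B_{j+1})^{1/2}\le C_a\Big(f(B_0)^{1/2}+\sum_{i=0}^jE(B_i)^{1/2}\Big).
\]
\end{lemma}

\begin{lemma}\label{lemthree}
There is $C_0\ge1$ with the following property. Given $0<a<b<1$ and $\ep>0$, there is $\delta>0$ such that every $\delta$-flat ball $B(P,r)$ satisfies
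\begin{equation}\label{three}
E(P,br)\le C_0E(P,ar)+\ep E(P,r).
\end{equation}
\end{lemma}

It is important that $C_0$ does not depend on $a$. The error term in \eqref{three} would still allow $E$ to vanish to infinite order at $P$. The next lemma removes it.

\begin{lemma}\label{lemdouble}
Let $\Lambda=2^{d+1}C_0$. There is $\delta_0>0$ such that $E(P,4r)\le\Lambda E(P,r)$ whenever $B(P,8r)$ is $\delta_0$-flat.
\end{lemma}

Let $p$ be the mean of $\nabla U$ over $B(P,r)$, and put
\[
F(P,r)=r^{-d}\int_{B(P,r)}\big(\one_T+|\nabla U-p|^2\big)+r\|\nabla h\|_{L^\infty(B(P,r))}.
\]
Then $E\le F$, and $F\le2\delta$ for a $\delta$-flat ball.

\begin{lemma}\label{lemdecay}
There is $a_0>0$ such that for each $a\in(0,a_0]$ there is $\delta>0$ with the following property. If $B(P,r)$ is $\delta$-flat and $\Theta(P)=0$, then $F(P,ar)\le2aF(P,r)$.
\end{lemma}

We deduce the theorem first and prove the lemmas afterwards.

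\begin{proof}[Proof of Theorem \ref{thmmain}]
Fix $a=\min\{a_0,1/(8C_0)\}$. By Lemma \ref{lemflat} we may assume that $B(0,1)$ is $\delta'$-flat, with $\delta'$ as small as we wish. Suppose that $B(0,a^i)$ is flat enough for Lemma \ref{lemdecay} for all $i\le j$. Then
\begin{equation}\label{upper}
E(0,a^i)\le F(0,a^i)\le2\delta'(2a)^i\qquad\text{for }i\le j+1 .
\end{equation}
Lemma \ref{lemdrift} shows that $B(0,a^{j+1})$ is $C\delta'$-flat, with $C$ independent of $j$. For small $\delta'$ the induction continues. So \eqref{upper} holds for all $i$, and every ball $B(0,r)$ with $r\le1$ is $C\delta'$-flat.

Let $r\le1/8$. Apply Lemma \ref{lemthree} in $B(0,4r)$ with $\ep=1/(2\Lambda)$, and then Lemma \ref{lemdouble}. If $\delta'$ is small, we get
\[
E(0,r)\le C_0E(0,ar)+\frac1{2\Lambda}E(0,4r)\le C_0E(0,ar)+\frac12E(0,r).
\]
Thus $E(0,r)\le2C_0E(0,ar)$. Iterating, and using \eqref{mono} and \eqref{upper},
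\[
E(0,1/8)\le(2C_0)^iE(0,a^i/8)\le2\cdot8^d\delta'(4C_0a)^i\longrightarrow0\qquad\text{as }i\to\infty .
\]
By Lemma \ref{lemdouble}, $E(0,1/2)=0$. So in $B(0,1/2)$ the set $T$ is null and $U$ is harmonic. By \eqref{sign}, the theorem holds with $v=U$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemdrift}]
Write $v_i=v_{B_i}$. By orthogonal projection,
\[
\int_{B_{i+1}}|\nabla v_{i+1}-\nabla v_i|^2\le\int_{B_i}|\nabla U-\nabla v_i|^2 .
\]
Interior estimates give $|\nabla v_{i+1}-\nabla v_i|\le C_aE(B_i)^{1/2}$ in $\frac34B_{i+1}$. Likewise $|\nabla v_0-\theta e|\le Cf(B_0)^{1/2}$ in $\frac34B_0$. Adding these bounds controls $|\nabla v_j-\theta e|$ in $\frac34B_j\supset B_{j+1}$. The remaining contribution to $f(B_{j+1})$ is at most $2a^{-d}E(B_j)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemthree}]
Suppose that \eqref{three} fails along a sequence with $\delta_k\to0$. Rescale so that $B(P,r)=B(0,1)$, and write $E_k(t)$ for the excess in $B(0,t)$. By \eqref{mono}, $E_k=E_k(1)>0$. The function $v_k$ is a competitor in $B(0,b)$, so the Main Lemma gives
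\[
\limsup\frac{E_k(b)}{E_k}\le\frac{\lambda(\overline B(0,b))}{b^d}\le C\frac{\mu(B(0,a))}{a^d}\le C^2\frac{\tau(B(0,a))}{a^d}\le C^2\liminf\frac{E_k(a)}{E_k}.
\]
This is a contradiction if $C_0\ge C^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemdouble}]
For $\beta>0$ let $E_\beta(P,r)=E(P,r)+\beta/r$. Both \eqref{mono} and \eqref{three} remain true for $E_\beta$. Call $(P,r)$ \emph{bad} if $E_\beta(P,4r)>\Lambda E_\beta(P,r)$.

\medskip\noindent\textbf{Claim.} \emph{There is $\delta>0$, independent of $\beta$, with the following property. If $(P,r)$ is bad and $B(P,8r)$ is $\delta$-flat, then there is a bad pair $(P',r')$ with $u(P')=0$, $r'=r/20$ and}
\[
B(P',8r')\subset B(P,6r),\qquad E_\beta(P',8r')\le\tfrac14E_\beta(P,8r).
\]

Assume the Claim, and suppose that $B(P,8r)$ is $\delta_0$-flat and $E(P,4r)>\Lambda E(P,r)$. For small $\beta$ the pair $(P,r)$ is bad and $E_\beta(P,8r)\le2\delta_0$. Repeated use of the Claim produces bad pairs $(P_j,r_j)$ with
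\[
E_\beta(P_j,8r_j)\le2\delta_04^{-j}.
\]
By Lemma \ref{lemdrift} each new ball $B(P_j,8r_j)$ is $C\delta_0$-flat, with $C$ independent of $j$. So if $\delta_0$ is small, the process never stops. This is impossible, because $E_\beta(P_j,8r_j)\ge\beta/(8r_j)\to\infty$.

\medskip\noindent\emph{Proof of the Claim.} Let $\ep>0$ be a small constant, to be fixed below. For small $\delta$ we may apply \eqref{three} in $B(P,5r)$ and in $B(P,8r)$:
\begin{align*}
E_\beta(P,4r)&\le C_0E_\beta(P,r)+\ep E_\beta(P,5r),\\
E_\beta(P,6r)&\le C_0E_\beta(P,r)+\ep E_\beta(P,8r).
\end{align*}
Since $(P,r)$ is bad, \eqref{mono} and the choice of $\Lambda$ show that in each line the term $C_0E_\beta(P,r)$ is at most half of the left side. Therefore
\begin{equation}\label{jump}
E_\beta(P,r)\le2\ep E_\beta(P,5r),\qquad E_\beta(P,6r)\le2\ep E_\beta(P,8r).
\end{equation}

Let $\Pi$ be the horizontal plane through $P$. By Lemma \ref{lemflat}, for small $\delta$, the set
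\[
B(P,7r)\cap\{\dist(\cdot,\Pi)>r'/10\}
\]
misses $T$, and $U$ is harmonic in it. Also, each point of $\Pi\cap B(P,7r)$ is within $r'/10$ of a zero of $u$. Take a maximal $r'/10$-separated subset of $\Pi\cap\overline B(P,5r)$ containing $P$, and move each of its points to such a zero, keeping $P$ fixed. We obtain zeros $Y_1=P,Y_2,\dots,Y_N$, with $N\le C_n$, such that:
\begin{itemize}
\item the balls $B(Y_i,r'/2)$ cover $\overline B(P,5r)\cap\{\dist(\cdot,\Pi)\le r'/5\}$;
\item any two of the $Y_i$ are joined by a chain of such points with steps at most $r'$;
\item $B(Y_i,8r')\subset B(P,6r)$ for every $i$.
\end{itemize}

Choose $\psi_i\in C_c^\infty(B(Y_i,r'))$ with $|\psi_i|+r|\nabla\psi_i|\le C$ and $\sum\psi_i=1$ on the covered set. Let $\varphi\in C_c^\infty(B(P,5r))$. Then $U$ is harmonic near the support of $(1-\sum\psi_i)\varphi$. By Poincar\'e's inequality,
\[
\int\nabla U\cdot\nabla\varphi=\sum_i\int\nabla\big(U-v_{B(Y_i,r')}\big)\cdot\nabla(\psi_i\varphi)\le C\|\nabla\varphi\|_{L^2}\sum_i\big(r^dE(Y_i,r')\big)^{1/2}.
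\]
The supremum of the left side over $\|\nabla\varphi\|_{L^2}\le1$ is $\|\nabla U-\nabla v_{B(P,5r)}\|_{L^2(B(P,5r))}$. As the balls $B(Y_i,r')$ also cover $T\cap B(P,5r)$, we conclude that
\begin{equation}\label{subadd}
E_\beta(P,5r)\le C\sum_iE_\beta(Y_i,r').
\end{equation}

Suppose that no pair $(Y_i,r')$ is bad. If $|Y_i-Y_j|\le r'$, then
\[
E_\beta(Y_j,r')\le4^dE_\beta(Y_i,4r')\le4^d\Lambda E_\beta(Y_i,r').
\]
Following chains from $P$, and using \eqref{subadd} and \eqref{mono}, we find that $E_\beta(P,5r)\le C_1E_\beta(P,r)$, with $C_1$ independent of $\ep$. If $2\ep C_1<1$, this contradicts the first inequality in \eqref{jump}.

Hence some pair $(Y_i,r')$ is bad, and we take $P'=Y_i$. By \eqref{mono} and the second inequality in \eqref{jump},
\[
E_\beta(P',8r')\le15^dE_\beta(P,6r)\le2\cdot15^d\ep\,E_\beta(P,8r).
\]
The Claim follows on taking $\ep$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemdecay}]
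We may assume that $P=0$ and $r=1$. We first show that, for each $\ep>0$ and sufficiently small $\delta$,
\begin{equation}\label{small}
E(0,1/2)\le\ep F(0,1).
\end{equation}
Otherwise there is a sequence as in the Main Lemma for which \eqref{small} fails. Then $E_k\le F_k\le C_\ep E_k$, where $F_k$ denotes $F(0,1)$. We again omit the index $k$, and we write $B_t=B(0,t)$.

Let $p$ be the mean of $\nabla U$ over $B_1$. Since $w\in H^1_0(B_1)$, we have $p=\nabla v(0)$. Also $\int_{B_1}|\nabla v-p|^2\le F_k$. Hence the functions $(\nabla v-p)/\sqrt{E_k}$ are precompact in $C(\overline B_{1/2})$, where they are bounded by $C_\ep|X|$.

The quadratic form $\int_{B_t}|\nabla z|^2-t^{-1}\int_{\partial B_t}z^2$ does not change when a linear function is subtracted from $z$. Since $u^2\ge U^2$, it follows that
\[
t^dW(0,t)\le\int_{B_t}\Big(|\nabla U-p|^2+\one_T\big(|\nabla u|^2-|\nabla U|^2\big)-h^2\one_Z\Big).
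\]
On the other hand, $\Theta(0)=0$ and \eqref{Wlow} give $W(0,t)\ge-C_\ep E_kt$. Write $\nabla U-p=\nabla w+(\nabla v-p)$. The mixed term integrates to $o(E_k)$, because $\nabla w/\sqrt{E_k}\rightharpoonup0$. So for $t<1/2$ with $\lambda(\partial B_t)=0$, division by $E_k$ gives in the limit
\[
-C_\ep t^{d+1}\le C_\ep t^{d+2}+\gamma(B_t)=C_\ep t^{d+2}-2\mu(B_t).
\]
Thus $t^{-d}\mu(B_t)\to0$ along a sequence $t\to0$. By \eqref{ML2}, $\mu=0$, and by \eqref{ML1}, $\lambda=0$. Hence $E(0,1/2)=o(E_k)$, a contradiction. This proves \eqref{small}.

Now let $v=v_{B_{1/2}}$ and $a\le1/4$. We have $\int_{B_{1/2}}|\nabla v-p|^2\le F(0,1)$, so
\[
|\nabla v-\nabla v(0)|^2\le Ca^2F(0,1)\quad\text{in }B_a .
\]
Comparing $\nabla U$ with the constant $\nabla v(0)$ in $B_a$, we get
\[
F(0,a)\le\big(2a^{-d}\ep+C_2a^2+a\big)F(0,1).
\]
Take $a_0=\min\{1/4,1/(2C_2)\}$ and $\ep=a^{d+1}/4$.
\end{proof}

\section{Applications}

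\begin{proof}[Proof of Theorem \ref{thmB}]
Divide $u$ and $h$ by $h(P)$, and rotate so that $\nu=e$. The zero set of the given blow-up is null, so $\Theta(P)=0$. Theorem \ref{thmmain} applies to $u_{P,r}$ for a small $r$ in the blow-up sequence.
\end{proof}

To pass to Poisson kernels we use the class introduced in \cite[Definition 5.1]{AC}.

\begin{defn}
A continuous function $u\ge0$ in $\OO$ is a \emph{weak solution} with coefficient $h$ if it is harmonic in $\Omega=\{u>0\}$, if $\Delta u=h\,\HH^n\res\pr$, and if
\begin{equation}\label{nondeg}
cr\le r^{-n}\int_{\partial B(P,r)}u\,d\HH^n\le Cr
\end{equation}
for $P\in\po\cap\OO$ and small $r$, with locally uniform positive constants.
\end{defn}

We use two results of \cite{AC}. By \S4 there, a weak solution is locally Lipschitz, $\Omega$ has locally finite perimeter, and $\Delta u$ is locally comparable to $\HH^n\res\po$. Hence $\HH^n(\OO\cap\po\setminus\pr)=0$. By Theorem 8.1 there, if $h$ is positive and H\"older continuous and $P\in\po\cap\OO$, there is $\sigma_0>0$ with the following property. If $r$ is small and $u=0$ in $B(P,r)\cap\{\langle X-P,\nu\rangle\ge\sigma_0r\}$, then $\Omega$ is bounded by a $C^{1,\alpha}$ graph near $P$.

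The following lemma is also known (compare \cite{W}).

\begin{lemma}\label{lemweak}
If $u$ is a weak solution with positive Lipschitz coefficient $h$, then $(u,Z)$ is stationary, where $Z=\{u=0\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemcomp}(a),
\[
\dv S(\nabla u)-h^2\nabla\one_Z=b\,\HH^n\res\pr
\]
for a locally bounded vector function $b$. Let $P\in\pr$ be a Lebesgue point of $b$, with outer normal $\nu$. By De Giorgi's structure theorem, $Z_{P,r}$ converges to $Z_0=\{\langle X,\nu\rangle>0\}$. Moreover any limit $u_0$ of $u_{P,r}$ vanishes on $Z_0$ and satisfies $\Delta u_0=h(P)\HH^n\res\nu^\perp$. So $u_0-h(P)\langle X,\nu\rangle^-$ is harmonic and vanishes in a half-space, hence everywhere. By Lemma \ref{lemcomp}(b), the rescaled identity converges to
\[
b(P)\,\HH^n\res\nu^\perp=\dv S(\nabla u_0)-h(P)^2\nabla\one_{Z_0}=0 .
\]
Thus $b=0$ almost everywhere, which is \eqref{inner}.
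\end{proof}

\begin{theorem}\label{thmweak}
Let $u$ be a weak solution in $\OO$ with positive Lipschitz coefficient $h$. Then the conclusions of Theorem \ref{thmA} hold in $\po\cap\OO$, with $u$ in place of $G$.
\end{theorem}

\begin{proof}
Let $\mathcal R$ be the set of points near which $\Omega$ is the region on one side of a $C^{1,\alpha}$ graph. Let $\mathcal C$ be the set of boundary points with $\Theta=0$, and let $\mathcal S$ be the rest of $\po\cap\OO$. By \eqref{nondeg}, no blow-up vanishes identically.

Let $P\in\mathcal C$. By Lemma \ref{lemW}(c), each blow-up at $P$ is a wedge of some slope $\theta>0$. If $\theta\ne h(P)$, then Theorem \ref{thmB} gives $u=|v|$ near $P$, with $\nabla v\neq0$. Then $\pr$ is empty near $P$ while $\Delta u\ne0$, which is absurd. So $\theta=h(P)$. The measures $\Delta u_{P,r}$ therefore subconverge to $2h(P)\HH^n\res\nu^\perp$, and \eqref{two} follows. Since $\Theta=\frac12$ on $\pr$, we have $\HH^n(\mathcal C)=0$.

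Next let $P\notin\mathcal C$, and suppose that a blow-up $u_0$ at $P$ is invariant along a subspace of dimension $n-1$. Then $u_0$ is a homogeneous function of two variables, so it is linear on each component of $\{u_0>0\}$. These components are half-spaces, and there is only one, because $|Z_0|>0$. Write it as $\{\langle X,\nu\rangle<0\}$. By Lemma \ref{lemcomp}(c), $Z_0$ is the opposite half-space, up to a null set. For small $r$ in the blow-up sequence, \eqref{nondeg} shows that the convex set
\[
B(P,r)\cap\{\langle X-P,\nu\rangle\ge\sigma_0r\}
\]
does not meet $\po$. It meets $Z$, so $u$ vanishes on it. Hence $P\in\mathcal R$.

Thus at a point of $\mathcal S$, the subspace along which a blow-up is invariant always has dimension at most $n-2$. We finish with Almgren's stratification argument (see \cite[\S3.4]{S2}). Fix $\delta>0$. For each $P\in\mathcal S$ there is $\ep>0$ such that, for $r<\ep$, the set
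\[
\{P'\in\po\cap B(P,r):\Theta(P')\le\Theta(P)+\ep\}
\]
lies within $\delta r$ of an $(n-2)$-plane through $P$. If not, blow up along radii for which this fails, with $\ep\to0$. By \eqref{Wlow}, every limit of rescaled points of these sets satisfies the hypothesis of Lemma \ref{lemW}(b). So all such limits lie in the invariance subspace of the blow-up, a contradiction.

Split $\mathcal S$ into countably many pieces, on each of which $\ep=1/i$ works for some integer $i$ and $\Theta$ oscillates by less than $1/i$. The part of a piece in a small ball of radius $r$ centered on it is covered by $C_n\delta^{2-n}$ balls of radius $C_n\delta r$ centered on it. Iterating, each piece has dimension at most $n-2+o(1)$ as $\delta\to0$. Hence $\dim\mathcal S\le n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Extend $h$ to a positive Lipschitz function on $\RR^{n+1}$, and extend $G$ by zero. An Ahlfors regular boundary satisfies Wiener's criterion, so $G$ is continuous in $\OO=\RR^{n+1}\setminus\{0\}$. There $\Delta G=h\,\HH^n\res\pr$. For $P\in\po$ and $r<|P|$, the Riesz formula (as used in \cite[\S3]{PT}) reads
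\[
r^{-n}\int_{\partial B(P,r)}G\,d\HH^n=\int_0^r\frac{\omega(B(P,t))}{t^n}\,dt .
\]
Ahlfors regularity now gives \eqref{nondeg}. So $G$ is a weak solution in $\OO$, and Theorem \ref{thmweak} applies.
\end{proof}

We close with three examples, each with constant $h$.

The singular cone in $\RR^3$ of \cite[\S2.7]{AC} is bounded by two circular cones. Its product with $\RR^{n-2}$ is a weak solution whose boundary has density less than $2$ everywhere, and for which $\dim\mathcal S=n-2$.

The sum of the Green functions of two equal tangent discs, with poles at the centers, is a weak solution away from the poles. Its product with $\RR^{n-1}$ has a set $\mathcal C$ of dimension $n-1$. At these points $u$ is not locally the absolute value of a harmonic function, so Theorem \ref{thmB} fails for $\theta=h(P)$.

Finally, the periodic solutions of \cite{BSS}, multiplied by $\RR^{n-1}$ and scaled down, satisfy all the hypotheses of Theorem \ref{thmmain} except $\Theta(0)=0$. That hypothesis therefore cannot be removed.

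\end{document}
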